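\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Kbar}{\overline{K}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
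\newcommand{\cS}{\mathcal{S}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fI}{\mathfrak{I}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\news}{\mathrm{new}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ad}{ad}

\title[New points over nilpotent extensions]{New points on curves over nilpotent extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

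\begin{document}

\begin{abstract}
Khawaja and Siksek conjecture that a hyperbolic curve over a number field
$K$ acquires no new integral points over $100\%$ of the extensions $L/K$
with given Galois group and given local conditions, ordered by
discriminant. For arbitrary projective curves this was known only for
quadratic extensions. We prove the conjecture for every hyperbolic curve,
over every number field, and for every family of Galois extensions with
nilpotent Galois group. In particular, if $C/K$ has genus at least $2$ and
$\ell$ is any prime, then $C(L)=C(K)$ for $100\%$ of cyclic extensions of
degree $\ell$. The proof is a sieve on Frobenius classes in a slowly
growing quotient of the pro-$\ell$ fundamental group of the curve.
\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a number field and let $Y/K$ be a \emph{hyperbolic curve}: the
complement of a reduced divisor of degree $r_Y\geq0$ in a smooth projective
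geometrically integral curve of genus $g_Y$, where $2g_Y-2+r_Y>0$. Fix a
model $\cY$ of finite type over a ring of $S_0$-integers of $K$, proper if
$Y$ is projective. A point of $Y(\Kbar)$ is \emph{integral} if it extends
to a point of $\cY$ over the integral closure of this ring. On a projective
curve all points are integral. The theorems of Siegel and Faltings say that
each number field contains only finitely many integral points. We are
interested in how often a field is generated by one, and for a finite
extension $L/K$ we put
\[
 \cY(L)_{\news}=\{y\in Y(L): y\text{ is integral and }K(y)=L\}.
\]

Let $G\leq S_n$ be transitive, with $n\geq2$. A \emph{$G$-extension} is an
extension $L/K$ of degree $n$ whose Galois closure $\widetilde L$ has group
$G$, as a permutation group. Galois extensions correspond to regular
permutation groups. A \emph{family} is a nonempty set consisting of all
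$G$-extensions for which $L\otimes_KK_v$ is prescribed at finitely many
places $v$. We order fields by the norm $\Nm\dd_L$ of the relative
discriminant.

\begin{conjecture}[Khawaja--Siksek {\cite[Conjectures 2 and 3]{KS}}]\label{conj}
In every family, $\cY(L)_{\news}=\varnothing$ for $100\%$ of the fields $L$.
\end{conjecture}

Khawaja and Siksek prove cases of this in degrees $2$ and $3$, for covers
of $\PP^1$ whose branch locus satisfies a Galois-theoretic condition.
Mocanu and \c Turca\c s \cite{MT} treat degree $n\leq5$ covers of elliptic
curves, of genus greater than $n^2+1$, under a condition of the same kind.
Barcau and \c Turca\c s \cite{BT} settle the quadratic case for all
projective curves, showing that there are $O(X/(\log X)^\delta)$ exceptions
up to $X$ for some $\delta>0$. In \cite{KS2}, further cases are deduced
from the $abc$ conjecture and Malle's conjecture. That paper also records
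that proofs of $abc$ have been announced; we make no use of $abc$.

For cyclic extensions the question goes back to Mazur and Rubin
\cite[Theorem~1.3]{MR}. Assuming that all geometric endomorphisms of the
Jacobian are defined over $K$, they find a positive density set of primes
$\ell$ for which infinitely many cyclic extensions of each degree $\ell^r$
add no points. Siksek \cite{Sik} and Viray--Vogt \cite{VV} obtain stronger
conclusions in prime degree for certain curves whose Jacobians have
rank~$0$.

The arguments of \cite{KS,KS2,MT,BT} start from a geometric description of
the points of degree $n$, for instance as fibres of a single map. When $n$
is large compared with the genus, these points move in linear systems of
large dimension. Those with Galois group $G$ come from rational points of
$Y^n/G$, about which little is known. Our method does not require a
description of the points.

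\subsection{Our results}
For $\gamma\in S_n$, let $\ind(\gamma)$ be $n$ minus the number of cycles
of $\gamma$, and let $a(G)$ be the least index of a nonidentity element of
$G$. Malle \cite{Mal} predicts that the number of $G$-extensions with
$\Nm\dd_L\leq X$ is $\gg X^{1/a(G)}$.

\begin{theorem}\label{thm:count}
Let $Y/K$ be a hyperbolic curve with model $\cY$, and let $G\leq S_n$ be
transitive and nilpotent. For every $\varepsilon>0$,
\[
 \#\{G\text{-extensions }L/K:\Nm\dd_L\leq X,\ \cY(L)_{\news}\neq\varnothing\}
 \ll\frac{X^{1/a(G)}}{(\log X)^{1-\varepsilon}}.
\]
\end{theorem}

\begin{theorem}\label{thm:main}
Conjecture~\ref{conj} holds for every hyperbolic curve over every number
field, and every family of Galois extensions with nilpotent Galois group.

More generally, it holds for every family of $G$-extensions such that $G$
is nilpotent and some element of index $a(G)$ lies in an abelian normal
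subgroup. The proportion of exceptions up to $X$ is $O((\log X)^{-\delta})$
for some $\delta>0$.
\end{theorem}

The theorem covers all abelian groups and all Galois extensions of prime
power degree. It also covers all transitive groups of nilpotency class $2$,
and all transitive nilpotent groups containing a transposition. Taking
$Y=\PP^1\setminus\{0,1,\infty\}$ gives the corresponding statements for the
$S_0$-unit equation. In prime degree we obtain a density one form of the
theorem of Mazur and Rubin, with no condition on the prime or on the
Jacobian.

\begin{corollary}\label{cor:cyclic}
Let $C/K$ be a smooth projective geometrically integral curve of genus at
least $2$, and let $\ell$ be any prime. Then $C(L)=C(K)$ for $100\%$ of
cyclic extensions $L/K$ of degree $\ell$.
\end{corollary}

For solvable groups the method gives an existence statement.

\begin{corollary}\label{cor:solvable}
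Suppose that $G$ has a nontrivial abelian normal subgroup. Then every
family of $G$-extensions contains infinitely many fields with
$\cY(L)_{\news}=\varnothing$.
\end{corollary}

For the nilpotent permutation groups outside Theorem~\ref{thm:main},
Theorem~\ref{thm:count} reduces the conjecture to Malle's lower bound for
the family, which we do not prove; see also Remark~\ref{rem:closure}. We
obtain no density statement for $G=S_n$ with $n\geq3$.

Here is an outline of the proof. A point over an $\ell$-extension gives a
homomorphism $\rho$ from $G_K$ to a finite group built from the pro-$\ell$
fundamental group of the curve. For a small prime $v$, the reduction of the
point confines $\rho(\mathrm{Frob}_v)$ to $(\Nm v)^{O(1)}$ conjugacy
classes. Because the fundamental group has exponential growth, a quotient
of very small nilpotency class already has many more classes than this, for
$(\log\log X)^5$ primes $v$ at once. On the other hand, $\rho$ is
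determined by its ramified primes and its values on $O((\log\log X)^2)$
generators. We fix these values and vary the ramified primes, and we show
that the restrictions at the primes $v$ are then almost never all satisfied
(Theorem~\ref{thm:sieve}). This fails only if inertia generates too small a
subgroup. In that case the points lift to a curve of large gonality, where
they can be counted by a theorem of R\'emond.

The argument can be seen as a Mordell--Weil sieve \cite{BS} for the
unipotent fundamental group, whose Diophantine use is due to Kim
\cite{Kim}. The idea of varying several ramified primes in a grid, so that
a deep layer is governed by the Frobenius of the last prime, is due to
Smith \cite{Smi}. We need a version for nonabelian groups which saves every
power of $\log X$. The groups of polynomial maps used for this are variants
of the cube groups of Host and Kra \cite{HK}. For the description of
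nilpotent extensions by their inertia data, compare Koymans--Pagano
\cite{KP}.

\subsection{Organisation of the paper}
Section~\ref{sec:sums} provides a substitute for the Riemann hypothesis,
valid after removing a sparse set of primes. Section~\ref{sec:sieve} proves
the sieve, and does not involve curves. Section~\ref{sec:frob} constructs
the homomorphisms attached to points and shows that their Frobenius
elements are restricted. In Section~\ref{sec:points} we combine these to
bound the ramification of points over $\ell$-extensions. The results stated
above are deduced in Section~\ref{sec:fields}.

Throughout, $X$ is sufficiently large in terms of the fixed data, on which
implied constants may depend, and
\[
 \cL=\log\log X,\qquad D=\exp(\cL^{1/2}),\qquad X_0=\exp(D^{20}).
\]
Every fixed power of $\cL$ is $o(D)$. We write $G_F$ for the absolute
Galois group of $F$. An \emph{$\ell$-extension} is a Galois extension of
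$\ell$-power degree.

\section{Character sums over primes}\label{sec:sums}

We need cancellation in character sums over primes much smaller than the
conductor, for fields whose degree grows with $X$. As in work on the
Chebotarev theorem for almost all fields \cite{PTW,LOS}, we obtain it
outside a small exceptional set.

For an Artin character $\chi$ of $G_\Q$, let $\chi(p)$ be the coefficient
of $p^{-s}$ in $L(s,\chi)$, and put
\[
 \cS(\chi)=\sum_{X_0<p\leq X}\frac{\chi(p)}p .
\]
We call $\chi$ \emph{monomial} if $\chi=\Ind_{G_F}^{G_\Q}\psi$ with $\psi$
of degree one. We then also write $\cS(\psi)$ for $\cS(\chi)$. It is the
sum of $\psi(\fP)/\Nm\fP$ over the primes $\fP$ of $F$ whose norm is a
rational prime in $(X_0,X]$.

\begin{definition}
A prime $q\in(X_0,X]$ is \emph{exceptional} if there is a monomial
character $\chi$ of degree at most $D$ and conductor at most $q^D$ such
that $\chi$ is unramified at all primes greater than $q$, every irreducible
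constituent of $\chi$ is ramified at $q$, and $|\cS(\chi)|>e^{-D}$.
\end{definition}

\begin{lemma}\label{lem:exceptional}
The sum of $1/q$ over the exceptional primes is $O(X_0^{-1/2})$.
\end{lemma}

\begin{proof}
By partial summation it suffices to show that at most $y^{1/2}$ exceptional
primes are at most $y$, for $X_0<y\leq X$. Choose a character for each of
them. The ramification conditions make these characters pairwise
orthogonal. Divide $(X_0,X]$ into at most $e^D$ intervals
$\mathcal J\subseteq(z,2z]$ with $z\geq X_0$. Each character satisfies
$|\sum_{p\in\mathcal J}\chi(p)/p|\geq e^{-2D}$ for some $\mathcal J$. Fix
$\mathcal J$, and suppose that this holds for $m$ of the characters. Put
\[
 Q=y^{D^4},\qquad t=\lceil5\log Q/\log z\rceil,\qquad T=(2z)^t.
\]
Let $a_\chi$ be the completely multiplicative function with
$a_\chi(p)=\chi(p)$ for $p>D^4$ and $a_\chi(p)=0$ otherwise, and let
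$\langle\chi,\chi'\rangle_T=\sum_ka_\chi(k)\overline{a_{\chi'}(k)}e^{-k/T}$.

With $\sigma=1+1/\log T$ we have $e^{-k/T}\leq(T/k)^\sigma$. Since
$\log\log T\ll\cL$, this gives
\begin{equation}\label{eq:diag}
 \langle\chi,\chi\rangle_T\leq eT\zeta(\sigma)^{2D^2}\leq Te^{D^3}.
\end{equation}
Now let $\chi\neq\chi'$. By Mackey's formula, $\chi\overline{\chi'}$ is a
sum of monomial characters, and by orthogonality none is induced from a
trivial character. So $L(s,\chi\overline{\chi'})$ is a product of entire
Hecke $L$-functions, of total degree at most $D^2$ and total conductor at
most $y^{2D^2}$. The convexity bound \cite[Theorem~5]{Rad} gives
$|L(s,\chi\overline{\chi'})|\leq y^{2D^2}(2+|s|)^{O(D^2)}$ for
$3/4\leq\operatorname{Re}s\leq3/2$. In this strip, consider the Euler
product for
\[
 L(s,\chi\overline{\chi'})^{-1}\sum_ka_\chi(k)\overline{a_{\chi'}(k)}k^{-s}.
\]
Its factor at an unramified prime $p>D^4$ is $\exp(O(D^4p^{-3/2}))$. There
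are at most $D^4+3D\log y$ other factors, each holomorphic and of modulus
at most $2^{D^2+1}$. The product is therefore holomorphic and at most
$y^{O(D^3)}$. Mellin inversion, with the contour moved to
$\operatorname{Re}s=3/4$, yields
\begin{equation}\label{eq:offdiag}
 |\langle\chi,\chi'\rangle_T|\leq T^{3/4}Q\leq Tz^{-t/20}.
\end{equation}

Write $(\sum_{p\in\mathcal J}\chi(p)/p)^t=\sum_{k\leq T}c_ka_\chi(k)$. The
$c_k$ do not depend on $\chi$, and they satisfy $0\leq c_k\leq(t/z)^t$ and
$\sum c_k\leq1$. Bombieri's form of Bessel's inequality
\cite[Lemma~1.5]{Mon}, with \eqref{eq:diag} and \eqref{eq:offdiag}, gives
\[
 me^{-4Dt}\leq\Bigl(\sum_kc_k^2e^{k/T}\Bigr)
 \max_\chi\sum_{\chi'}|\langle\chi,\chi'\rangle_T|
 \leq e(2t)^t\bigl(e^{D^3}+mz^{-t/20}\bigr).
\]
Here $t\leq1+5D^{-16}\log y$, so $2et\leq e^D$. Also
$e^{5D}z^{-1/20}\leq1/2$. Hence $m\leq2e^{5Dt+D^3}\leq y^{1/4}$, and summing
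over $\mathcal J$ completes the proof.
\end{proof}

The next lemma follows an argument of Uchida \cite{Uch} and van der Waall.

\begin{lemma}\label{lem:monomial}
A monomial representation of a finite group is a direct sum of monomial
representations on each of which every nilpotent normal subgroup acts
either trivially or without nonzero fixed vectors.
\end{lemma}

\begin{proof}
Take a decomposition into as many monomial summands as possible, and let
$\Ind_H^E\psi$ be one of them. Passing to a quotient, we may assume that it
is faithful. Suppose that a nontrivial nilpotent normal subgroup fixes a
nonzero vector, and let $Z$ be its centre. Then both the trivial character
and a nontrivial character of $Z$ occur in $\Ind_H^E\psi$, and hence in
$V=\Ind_H^{HZ}\psi$. Now $V|_Z=\Ind_{H\cap Z}^Z\psi$ is multiplicity free.
So $HZ$ permutes its eigenlines, with at least two orbits, and each orbit
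spans a monomial representation. Inducing these to $E$ contradicts
maximality.
\end{proof}

Let $\cN$ be the closed normal subgroup of $G_\Q$ generated by the inertia
groups at all primes greater than $X_0$.

\begin{proposition}\label{prop:sums}
Let $\psi$ be a character of $G_F$ of degree one and finite order, cutting
out the field $F_\psi$. Suppose that $[F_\psi:\Q]\leq D^{1/4}$, and that at
most $D^{1/4}$ rational primes ramify in $F_\psi$, all of them at most $X$
and none exceptional. Suppose also that $\cN$ acts on
$\Ind_{G_F}^{G_\Q}\psi$ through a nilpotent group, and that $\psi$ is
nontrivial on $\cN\cap G_F$. Then $|\cS(\psi)|\leq De^{-D}$.
\end{proposition}

\begin{proof}
By Mackey's formula, $\cN$ has no nonzero fixed vector in $\Ind\psi$.
Decompose $\Ind\psi$ by Lemma~\ref{lem:monomial}, let $\chi$ be a summand,
and let $q$ be its largest ramified prime. Then $q>X_0$. The inertia groups
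at $q$ generate a nontrivial nilpotent normal subgroup of the image, so
every constituent of $\chi$ is ramified at $q$. The conductor of $\chi$
divides $\disc F_\psi$, in which every prime has exponent at most
$2[F_\psi:\Q]^2$. It is therefore at most $q^D$. As $q$ is not exceptional,
$|\cS(\chi)|\leq e^{-D}$. There are at most $D$ summands.
\end{proof}

\section{A sieve for Frobenius elements}\label{sec:sieve}

\subsection{Generators and duality}
Fix a prime $\ell$ and a finite set $S$ of primes of $K$ containing the
divisors of $\ell\disc K$. Let $M/K$ be a Galois extension of bounded
degree, let $M(\ell)$ be its maximal pro-$\ell$ extension, and put
$\cG=\Gal(M(\ell)/K)$. The field $M(\ell)$ has no cyclic extension of
degree $\ell$. Thus every cocycle of $G_K$ with values in a finite
$\FF_\ell[\cG]$-module factors through $\cG$. For $\fp\notin S$, fix a
place of $\Kbar$ above $\fp$ and a topological generator $t_\fp$ of its
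inertia group in $\Gal(M(\ell)/M)$.

\begin{lemma}\label{lem:generators}
The group $\cG$ is topologically generated by the $t_\fp$ with
$\fp\notin S$, together with $O(1+\log|\disc M|)$ further elements.
\end{lemma}

\begin{proof}
Let $M'/M$ be the maximal abelian extension of exponent $\ell$ unramified
outside $S$ and infinity. By class field theory and the trivial bound for
the class number, $\Gal(M'/M)$ has rank $O(1+\log|\disc M|)$. Adjoin to the
$t_\fp$ lifts of a basis of this group and lifts of the elements of
$\Gal(M/K)$. The closed subgroup so generated contains an inertia group at
every prime of $M$ outside $S$. Its intersection with $\Gal(M(\ell)/M)$
therefore surjects onto the Frattini quotient, and so is the whole group.
\end{proof}

For a finite $\FF_\ell[G_K]$-module $W$, put $W^*=\Hom(W,\mu_\ell)$. We use
the following standard form of Poitou--Tate duality
\cite[Theorems~I.2.6 and I.4.10]{Mil}.

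\begin{lemma}\label{lem:PT}
Let $\Sigma$ be a finite set of places containing the archimedean places,
those above $\ell$, and those where $W$ ramifies. Let $\cV$ be a finite set
of primes outside $\Sigma$. Then the following are exact annihilators of
each other under the sum of the local pairings at $\cV$:
\begin{enumerate}
\item the image in $\prod_{v\in\cV}H^1_{\mathrm{ur}}(K_v,W)$ of the classes
in $H^1(K,W)$ which are unramified outside $\Sigma$;
\item the image in $\prod_{v\in\cV}H^1(K_v,W^*)/H^1_{\mathrm{ur}}(K_v,W^*)$
of the classes in $H^1(K,W^*)$ which are locally trivial at $\Sigma$ and
unramified outside $\cV$.
\end{enumerate}
\end{lemma}

\subsection{Uniform families}
For the rest of this section assume that $\mu_\ell\subset M$ and
$\log|\disc M|\leq\cL^2$. All estimates are uniform in such $M$. A prime of
$K$ is \emph{large} if its norm is a rational prime in $(X_0,X]$. Large
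primes are unramified in $M$. A prime is \emph{admissible} if it has norm
at most $X$ and does not lie above an exceptional prime. Let $\nu$ be the
probability measure on the primes of norm at most $X$ with $\nu(\fp)$
proportional to $1/\Nm\fp$, so that
\[
 \nu(\fp)\leq1/\Nm\fp\leq2\cL\,\nu(\fp).
\]
We also write $\nu$ for the product measure on tuples of primes.

\begin{definition}\label{def:uniform}
Let $\Sigma\supseteq S$ be a set of admissible primes containing those
ramified in $M$. Let $\Theta\subset\cG$ be a set which, together with the
$t_\fp$ for $\fp\notin\Sigma$, generates $\cG$. Let $E$ be a finite group
with elements $\gamma_i$, $i\in I$, such that $\gamma_i^\ell=1$. Assume that
$|\Sigma|+|\Theta|+|I|=O(\cL^2)$. Let $A$ be a set of tuples
$x=(\fp_i)_{i\in I}$ of distinct large admissible primes outside $\Sigma$,
with $\Nm\fp_i\equiv1\pmod\ell$. A \emph{uniform family} is a collection of
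continuous surjections $\rho_x:\cG\to E$, $x\in A$, such that
\begin{enumerate}
\item $\rho_x$ is unramified outside $\Sigma$ and the entries of $x$;
\item $\rho_x(t_{\fp_i})=\gamma_i$ for all $i\in I$;
\item the restriction of $\rho_x$ to $\Theta$ does not depend on $x$.
\end{enumerate}
We write $\Gamma$ for the normal closure of the $\gamma_i$ in $E$. It is an
$\ell$-group.
\end{definition}

If we fix some coordinates of $x$, adding these primes to $\Sigma$ and
their inertia generators to $\Theta$, we again have a uniform family. By
the \emph{density} of a subset in a finite set we mean the proportion of
its elements lying in the subset.

\begin{theorem}\label{thm:sieve}
Let $c,\lambda\geq2$ be integers with $(4c\lambda^2)^c\leq\cL^{1/3}$.
Consider a uniform family in which $|E|\leq2^\lambda$ and $\Gamma$ has
nilpotency class at most $c$. Suppose that there are disjoint subsets
$I_1,\dots,I_c$ of $I$ such that each set $\{\gamma_i:i\in I_a\}$ has
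normal closure $\Gamma$ in $E$.

Let $\cV$ be a set of $\lceil\cL^5\rceil$ primes outside $\Sigma$, of norm
at most $X_0$, with Frobenius elements $\phi_v$. Suppose that for each
$v\in\cV$ the elements $\rho_x(\phi_v)$, $x\in A$, lie in a set
$\cK_v\subseteq E$ which is stable under conjugation by $\Gamma$ and has
density at most $1/2$ in every coset of $[\Gamma,\Gamma]$. Then
$\nu(A)\leq\exp(-\cL^4)$.
\end{theorem}

\subsection{Proof of Theorem~\ref{thm:sieve}}
Put $\theta=2^{-|\cV|/\lambda}$ and $R=4c\lambda^2$.

\smallskip\noindent\emph{Step 1. Reduction to one layer.}
Let $\Gamma=\Gamma_1\supseteq\Gamma_2\supseteq\cdots$ be the lower central
series, and put $\Gamma_0=E$. For $1\leq k\leq c$, multilinearity of
commutators shows that $\Gamma_k/\Gamma_{k+1}$ is killed by $\ell$ and is
generated by the elements
\begin{equation}\label{eq:commutator}
 [\gamma_{i_1}^{g_1},[\gamma_{i_2}^{g_2},\dots,
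 [\gamma_{i_{k-1}}^{g_{k-1}},\gamma_{i_k}^{g_k}]\dots]],
 \qquad i_a\in I_a,\quad g_a\in E.
\end{equation}
So there is a chain $\Gamma_2=Z_0\supset Z_1\supset\dots\supset Z_u=1$ of
normal subgroups of $E$, with $u\leq\lambda$, having the following
property. For each $a$ there is $k\geq2$ such that
$\Gamma_{k+1}\subseteq Z_a\subset Z_{a-1}\subseteq\Gamma_k$, and
$Z_{a-1}/Z_a$ is the normal closure of a single element
\eqref{eq:commutator}.

For $y\in E^\cV$ let $d_a(y)$ be the density of $\prod_v\cK_v$ in the coset
$Z_a^\cV y$, and put
\[
 \cK^{(a)}=\{y\in E^\cV:0<d_{a-1}(y)\leq\theta\,d_a(y)\}.
\]
On $\prod_v\cK_v$ we have $d_0\leq\theta^\lambda$ and $d_u=1$, so the sets
$\cK^{(a)}$ cover this product. Each $\cK^{(a)}$ is a union of cosets of
$Z_a^\cV$ and is stable under conjugation by $\Gamma^\cV$. By Markov's
inequality it has density at most $\theta$ in every coset of $Z_{a-1}^\cV$.

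Fix $a$, keep only those $x$ with $(\rho_x(\phi_v))_v\in\cK^{(a)}$, and
replace $E$ and the $\Gamma_i$ by their images modulo $Z_a$. Fix all
coordinates of $x$ other than the $k$ occurring in \eqref{eq:commutator},
and call these $1,\dots,k$. We now have $2\leq k\leq c$ and
$\Gamma_{k+1}=1$. Let $Z$ be the normal closure of \eqref{eq:commutator}.
All the vectors $(\rho_x(\phi_v))_v$ lie in a set $\cK\subseteq E^\cV$
which is stable under conjugation by $\Gamma^\cV$ and has density at most
$\theta$ in every coset of $Z^\cV$. It suffices to prove that
$\nu(A)\leq\exp(-2\cL^4)$ in this situation.

\smallskip\noindent\emph{Step 2. A grid of primes.}
Choose $R$-tuples of primes $B_1,\dots,B_{k-1}$ at random, all entries
independent with law $\nu$. Put $B=B_1\times\dots\times B_{k-1}$ and
$\beta=R^{k-1}$, and note that $\lambda\beta\leq\cL^{1/3}$. Let
\[
 A_B=\{\fp:(b,\fp)\in A\text{ for all }b\in B\}.
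\]
Jensen's inequality, applied in each of the first $k-1$ coordinates in
turn, shows that $\nu(A)^\beta$ is at most the expected value of
$\nu(A_B)$. The probability that some $B_i$ repeats a large prime is at
most $kR^2/X_0$. It therefore suffices to show that
\begin{equation}\label{eq:goal}
 \nu(A_B)\leq X_0^{-1}+\exp(-3\beta\cL^4)
\end{equation}
when each $B_i$ has distinct entries. We may assume that $A_B$ is nonempty.
Then $B_1,\dots,B_{k-1},A_B$ are pairwise disjoint sets of large admissible
primes outside $\Sigma$.

\smallskip\noindent\emph{Step 3. Linearisation.}
For $\fp\in A_B$ consider
$\varrho_\fp=(\rho_{(b,\fp)})_{b\in B}:\cG\to E^B$. We regard $E^B$ as the
group of functions $B\to E$. The map $\varrho_\fp$ sends $\Theta$ to
constant functions, and $t_\fp$ to the constant $\gamma_k$. For
$\fq\in B_i$, it sends $t_\fq$ to the function equal to $\gamma_i$ where
$b_i=\fq$ and to $1$ elsewhere. It kills the remaining generators. So its
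image $\mathcal E$ is independent of $\fp$, and contains all constants. Let
$\widetilde W$ be the normal closure of $\gamma_k$ in $\mathcal E$. Taking
commutators of conjugates of the functions just described, we obtain the
function supported at any given $b\in B$ with value \eqref{eq:commutator}.
Hence
\[
 Z^B\subseteq\widetilde W\subseteq\Gamma^B.
\]

For $T\subseteq\{1,\dots,k-1\}$ and $s\geq0$, let $\cH_{T,s}$ be the group
of functions $B\to\Gamma_{|T|+s}$ depending only on the coordinates in $T$.
Let $\cH_s$ be the group generated by all the $\cH_{T,s}$. We have
$[\cH_{T,s},\cH_{T',s'}]\subseteq\cH_{T\cup T',s+s'}$. It follows that each
$\cH_s$ is normal in $\cH_0$ and that $\cH_1/\cH_2$ is abelian, killed by
$\ell$. It also follows that $\cH_2$ is the product of the groups
$\cH_{T,2}$, taken in order of decreasing $|T|$. The factor with $|T|=k-1$
is trivial, so
\begin{equation}\label{eq:H2}
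 \log_2|\cH_2|\leq\lambda\bigl((R+1)^{k-1}-R^{k-1}\bigr)
 \leq\frac{2k\lambda\beta}R\leq\frac\beta{2\lambda}.
\end{equation}
Since $\mathcal E\subseteq\cH_0$ and $\gamma_k\in\cH_1$, we have
$\widetilde W\subseteq\cH_1$. Thus
\[
 W=\widetilde W/(\widetilde W\cap\cH_2)
\]
is an $\FF_\ell$-vector space, with $|W|\leq2^{\lambda\beta}$. Modulo
$\widetilde W$ the maps $\varrho_\fp$ agree on generators, so they
coincide. They therefore all define the same action of $\cG$ on $W$ by
conjugation. The image $w$ of $\gamma_k$ generates $W$ as a $\cG$-module.

Fix $\fp_0\in A_B$. Let $\Sigma'$ consist of $\Sigma$, the entries of the
$B_i$, the prime $\fp_0$ and the archimedean places. The module $W$ is
unramified outside $\Sigma'$. For $\fp\in A_B\setminus\{\fp_0\}$, let
$f_\fp(\sigma)\in W$ be the image of
$\varrho_\fp(\sigma)\varrho_{\fp_0}(\sigma)^{-1}$. Then $f_\fp$ is a
cocycle, unramified outside $\Sigma'\cup\{\fp\}$, with $f_\fp(t_\fp)=w$.

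Let $y=(\varrho_{\fp_0}(\phi_v))_v$. Consider the set of
$\alpha\in\widetilde W^\cV$ such that $\alpha y$, evaluated at any
$b\in B$, lies in $\cK$. It has density at most $\theta^\beta$ in every
coset of $(Z^B)^\cV$. By \eqref{eq:H2}, its image in $W^\cV$ has density at
most $\theta^\beta|\cH_2|^{|\cV|}\leq\theta^{\beta/2}$. Conjugating
$\alpha y$ by $\widetilde W^\cV$ shows that this image is invariant under
translation by $\prod_v(\phi_v-1)W$. So the localisations of all the
$f_\fp$ lie in a subset
\begin{equation}\label{eq:Omega}
 \Omega\subseteq\mathcal W:=\prod_{v\in\cV}W/(\phi_v-1)W
 =\prod_{v\in\cV}H^1_{\mathrm{ur}}(K_v,W),
 \qquad|\Omega|\leq\theta^{\beta/2}|\mathcal W|.
\end{equation}

\smallskip\noindent\emph{Step 4. Reciprocity.}
A cocycle with values in $W$ which is unramified outside $\Sigma'$ is
determined by its values on $O(\cL^2)$ generators. So Lemma~\ref{lem:PT}
provides a vector space $\cD$ of cocycles $h:\cG\to W^*$, locally trivial
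at $\Sigma'$ and unramified outside $\cV$, which maps injectively to the
dual of $\mathcal W$ and satisfies
\begin{equation}\label{eq:D}
 |\cD|\geq|\mathcal W|\exp(-O(\lambda\beta\cL^2)).
\end{equation}
Let $F$ be the fixed field of the stabiliser of $w$ in $G_{K(\mu_\ell)}$.
For $h\in\cD$ the formula $\psi_h(\sigma)=h(\sigma)(w)$ defines a character
$G_F\to\mu_\ell$, unramified outside $\cV$. We regard it as complex valued.

Let $\fp\in A_B\setminus\{\fp_0\}$. Frobenius at the chosen place above
$\fp$ conjugates $t_\fp$ to $t_\fp^{\Nm\fp}$, and
$\Nm\fp\equiv1\pmod\ell$. So the decomposition group fixes $w$ and
$\mu_\ell$, and this place gives a prime $\fP$ of $F$ with
$\Nm\fP=\Nm\fp$. Up to an unramified class, $f_\fp$ is locally $\eta w$ for
a ramified character $\eta:G_{K_\fp}\to\FF_\ell$. Hence
\[
 \inv_\fp(f_\fp\cup h)=\inv_\fp(\eta\cup\psi_h)=\iota(\psi_h(\fP)),
\]
where, by local duality, $\iota:\mu_\ell\to\frac1\ell\Z/\Z$ is an
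isomorphism independent of $h$. Global reciprocity says that
\[
 \inv_\fp(f_\fp\cup h)=-\sum_{v\in\cV}\inv_v(f_\fp\cup h).
\]
Thus $h\mapsto\psi_h(\fP)$ belongs to a set of at most $\ell|\Omega|$
characters of $\cD$, independent of $\fp$. Orthogonality of characters,
\eqref{eq:Omega} and \eqref{eq:D} now give
\begin{equation}\label{eq:orth}
 \nu(A_B\setminus\{\fp_0\})
 \leq\frac{\ell|\Omega|}{|\cD|}\sum_{h\in\cD}|\cS(\psi_h)|
 \leq\theta^{\beta/2}e^{O(\lambda\beta\cL^2)}\sum_{h\in\cD}|\cS(\psi_h)|.
\end{equation}

\smallskip\noindent\emph{Step 5. The character sums.}
The field cut out by $\psi_h$ lies in $M(\ell)$ and has degree $O(|W|)$,
which is at most $D^{1/4}$. Only primes below $\Sigma'\cup\cV$ ramify in
it. The group $\cN$ fixes all conjugates of $M$, so it acts on $\Ind\psi_h$
through an $\ell$-group. Proposition~\ref{prop:sums} therefore applies
unless $h$ lies in the subspace $\cD_1$ on which $\psi_h$ is trivial on
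$\cN\cap G_F$. Since $|\cD|\leq|W|^{|\cV|}\leq\exp(\cL^6)$, the terms with
$h\notin\cD_1$ contribute at most $1$ to the last sum in \eqref{eq:orth}.

It remains to bound $|\cD_1|$. Let $\cN'$ be the kernel of the action of
$\cN$ on $W$. For $h\in\cD_1$, the set $h(\cN')$ is a $G_K$-submodule of
$W^*$ which annihilates the generator $w$, so it is zero. Thus $h|_\cN$ is
a cocycle of $\cN/\cN'$. This group has order at most $2^{\lambda\beta}$,
so there are at most $|W|^{\lambda\beta}$ possibilities for $h|_\cN$. If
$h|_\cN=0$, then $h$ takes values in $(W^*)^\cN$, which is dual to the
coinvariants $W_\cN$. The $t_\fq$ with $\fq\in B_i$ act trivially on
$W_\cN$. So $W_\cN$ is spanned by the conjugates of $w$ under constants,
and these are images of constants. This gives $|W_\cN|\leq|E|$. An element
of $\cD$ is determined by its values on tame inertia generators at $\cV$,
whence
\[
 |\cD_1|\leq|W|^{\lambda\beta}|E|^{|\cV|}
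 \leq e^{\cL}\theta^{-\lambda^2}\leq e^{\cL}\theta^{-\beta/4}.
\]
The last inequality uses $k\geq2$, which gives $\beta\geq R$. For
$h\in\cD_1$ we use the trivial bound $|\cS(\psi_h)|\leq[F:\Q]\cL$. The
right side of \eqref{eq:orth} is then at most
$\theta^{\beta/4}\exp(O(\lambda\beta\cL^2))$. Since
$\theta\leq2^{-\cL^5/\lambda}$ and $\lambda\leq\cL^{1/3}$, this proves
\eqref{eq:goal}. \qed

\section{Frobenius classes of points}\label{sec:frob}

\subsection{Passing to a cover}
We first replace $Y$ by a projective curve whose genus is large compared
with the logarithm of the degree of the points. The following lemma is in
the spirit of \cite[\S2]{Poo}.

\begin{lemma}\label{lem:gonality}
If an elementary abelian $\ell$-group $T$ acts faithfully on a smooth
projective curve over $\Kbar$ of gonality $\gamma$, then
$|T|\leq84\ell^2\gamma^4$.
\end{lemma}

\begin{proof}
Let $\varphi$ be a function of degree $\gamma$, and let $F$ be the field
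generated over $\Kbar$ by its $T$-conjugates. It has index at most $\gamma$
in the function field, so the kernel of $T\to\Aut F$ has order at most
$\gamma$. The field $F$ is generated by $\varphi$ and at most
$\log_2\gamma$ conjugates. It is therefore generated by $\varphi$ and one
linear combination of these, of degree at most $\gamma^2$. By Riemann's
inequality, $F$ has genus at most $\gamma^3$. The image of $T$ in $\Aut F$
has order at most $6\ell^2$ if this genus is at most $1$. Otherwise it has
order at most $84\gamma^3$, by Hurwitz's bound.
\end{proof}

\begin{lemma}\label{lem:cover}
Fix $\cY$, a prime $\ell$ and an integer $n_0\geq1$. There exist a finite
Galois extension $K_0/K$ containing $\mu_\ell$, a smooth projective
geometrically integral curve $C/K_0$ of genus $g\geq2$, a point
$o\in C(K_0)$, an integer $d$, and a finite set $S$ of primes of $K$
containing the divisors of $\ell\disc K_0$, with the following properties.
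\begin{enumerate}
\item Embed $C$ in its Jacobian $J$ using $o$. Let $C'\to C$ be the
pullback of $[\ell]:J\to J$, and let $J'$ be the Jacobian of $C'$. Then
$C'$ has geometric gonality greater than $2\ell d$. The points of $J[\ell]$
and $J'[\ell]$ are defined over $K_0$, and $C$ and $C'$ have good reduction
outside $S$.
\item For $P\in C(\Kbar)$ let $L_P$ be the Galois closure of $K_0(P)/K$.
Let $y$ be an integral point of $Y$ such that the Galois closure
$\widetilde L$ of $K(y)/K$ has degree at most $n_0$. Then there is
$P\in C(\Kbar)$ such that $[L_P:K_0]\leq d$ and $L_P$ is an
$\ell$-extension of $\widetilde LK_0$, unramified outside $S$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Q$ be the quotient of the geometric pro-$\ell$ fundamental group of
$Y$ by a small characteristic open subgroup. Let $Y_1$ be the corresponding
cover and $C$ its smooth completion. We can make $|Q|$ arbitrarily large,
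and all ramification indices at the punctures at least $4$. Then
$2g-2\geq|Q|/4$ by Riemann--Hurwitz. Put $d=n_0|Q|^{n_0}$. The group
$(\Z/\ell)^{2g}$ acts faithfully on $C'$, so Lemma~\ref{lem:gonality} gives
the gonality bound once $|Q|$ is large.

Since the subgroup is characteristic, $\Kbar(Y_1)/K(Y)$ is Galois. So for
every sufficiently large finite Galois extension $K_0/K$, the curve $Y_1$
has a model over $K_0$ such that $Y_1\to Y$ is finite \'etale and Galois,
with $\Gal(Y_1/Y_{K_0})=Q$. Choose $K_0$, $o$ and $S$ so that (1) holds and
this cover extends to a finite \'etale cover of $\cY$ away from $S$. Let
$P\in Y_1(\Kbar)$ lie above $y$. Then $K_0(P)/K(y)$ is Galois and
unramified outside $S$, and $\Gal(K_0(P)/K_0(y))$ embeds in $Q$. The field
$K_0(P)$ has at most $n_0$ conjugates over $K$, and (2) follows.
\end{proof}

We keep this notation from now on. The set $S$ may be enlarged.

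\subsection{A quotient of the fundamental group}\label{sec:quotient}
In the rest of this section, $n\geq2$ is a fixed integer, and we consider
points with $[L_P:K]=n$. Put
\[
 i_0=\lceil2\log\log\cL\rceil,\qquad j=ni_0.
\]
Fix $m$ with $\ell^m\nmid n^{n+1}$, and let $K_1$ be the Galois closure of
$K_0(J[\ell^m])/K$. By Bogomolov's theorem \cite{Bog}, some element of
$G_{K_1}$ acts on $T_\ell J$ as a scalar $u$ of infinite order. Put
\[
 e=\max_{1\leq i\leq j}v_\ell(u^{ni}-1)=O(\log j),\qquad s=m+je.
\]
A \emph{test prime} is a prime $v\notin S$ of norm at most $\cL^6$ having a
Frobenius element $\phi_v\in G_{K_1}$ which acts on $J[\ell^{e+1}]$ as $u$.
We fix such a $\phi_v$ for each test prime.

There are at least $2\cL^5$ test primes. Indeed, the normal closure of
$K_1(J[\ell^{e+1}])$ over $\Q$ has degree $j^{O(1)}$ and is unramified
outside a fixed set, so it has root discriminant $j^{O(1)}$. By the
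effective Chebotarev theorem and Stark's bound for the exceptional zero
\cite[Theorems~1.3 and~1.4]{LO}, each Frobenius class over $K$ contains at
least $j^{-O(1)}\cL^6/\log\cL$ primes of norm at most $\cL^6$.

Let $\Delta$ be the pro-$\ell$ fundamental group of $C_{\Kbar}$ based at
$o$, with its action of $G_{K_0}$. Let $\fI$ be the augmentation ideal of
$\Z_\ell[[\Delta]]$, and put $\gr_i=\fI^i/\fI^{i+1}$. By Labute's theorem
\cite{Lab}, each $\gr_i$ is a free $\Z_\ell$-module, and
\begin{equation}\label{eq:labute}
 \bigoplus_{i\geq0}\gr_i=
 \Z_\ell\langle a_1,b_1,\dots,a_g,b_g\rangle\Big/\Bigl(\sum_i[a_i,b_i]\Bigr)
\end{equation}
for any symplectic basis $a_i,b_i$ of $\gr_1=T_\ell J$. Define
\[
 \Lambda=\Z_\ell[[\Delta]]/(\fI^{j+1},\ell^s).
\]
We also write $\fI$ for the image of this ideal in $\Lambda$. Let $H$ be
the image of $\Delta$ in $\Lambda^\times$; it surjects onto $J[\ell]$. Let
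$\Phi$ be the image of $G_{K_0}$ in $\Aut\Lambda$, and put
$\Pi=H\rtimes\Phi$.

\begin{lemma}\label{lem:sizes}
The group $\Pi$ is an $\ell$-group. There are integers $c,\lambda\geq2$
with $\lambda=(\log\cL)^{O(1)}$ and $(4c\lambda^2)^c\leq\cL^{1/3}$, such
that $|\Pi\wr S_n|\leq2^\lambda$ and every $\ell$-subgroup of $\Pi\wr S_n$
has class at most $c$.
\end{lemma}

\begin{proof}
We have $\log|H|\ll s(2g)^{j+1}$ and $|\Phi|\leq|H|^{2g}$, so we may take
$\log\lambda=O(j)$. The group $\Pi$ acts faithfully on $\Lambda$ by
$(h,\alpha)x=h\alpha(x)$. Let $\fm=(\ell,\fI)$, so that $\fm^{j+s}=0$. As
$J[\ell]$ is rational over $K_0$, the action on each $\fm^i/\fm^{i+1}$ is
trivial, and $\Pi$ is an $\ell$-group. An $\ell$-subgroup of $\Pi\wr S_n$
acts on $(\fm^i/\fm^{i+1})\otimes\FF_\ell^n$ through a unipotent action on
$\FF_\ell^n$. So it acts trivially on the quotients of a filtration of
$\Lambda^n$ of length $c=n(j+s)$, and has class at most $c$. Finally,
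$c\log(4c\lambda^2)=O(j^3)=o(\log\cL)$.
\end{proof}

Let $C_H\to C$ be the $H$-torsor over $K_0$ defined by $\Delta\to H$, with
a rational point above $o$. By good reduction \cite[Exp.~XIII]{SGA1}, the
action of $G_{K_0}$ on $\Delta$ is unramified outside $S$, and $C_H$
extends to an \'etale torsor over the smooth proper model of $C$ away from
$S$. Let $\widetilde P\in C_H(\Kbar)$ lie above $P$. For
$\tau\in G_{K_0(P)}$, write $\tau\widetilde P=\widetilde Ph$ and put
$\kappa_{\widetilde P}(\tau)=(h,\tau)\in\Pi$. This is a homomorphism,
unramified outside $S$. Changing $\widetilde P$ conjugates it by an element
of $H$.

For each $P$ with $[L_P:K]=n$, choose $\widetilde P$ and coset
representatives $g_1=1,g_2,\dots,g_n$ for $G_K/G_{L_P}$. Inducing
$\kappa_{\widetilde P}$ from $G_{L_P}$ gives a homomorphism
\[
 \rho_P:G_K\longrightarrow\Pi\wr S_n.
\]
It satisfies $\rho_P^{-1}(\Pi^n)=G_{L_P}$, and
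$\rho_P(\tau)=(\kappa_{\widetilde P}(g_i^{-1}\tau g_i))_i$ for
$\tau\in G_{L_P}$. The field cut out by $\rho_P$ is thus an
$\ell$-extension of $L_P$, unramified outside $S$.

\subsection{Few Frobenius classes occur}
Let $\mathcal I\subseteq G_K$ be the closed subgroup generated by all
inertia groups at primes outside $S$. It lies in $G_{K_0}$ and acts
trivially on $\Delta$. Fix a subgroup $E\subseteq\Pi\wr S_n$ and a normal
subgroup $\Gamma$ of $E$. Let $\mathcal P$ be a nonempty set of points with
\[
 [L_P:K]=n,\qquad\rho_P(G_K)=E,\qquad\Gamma\subseteq\rho_P(\mathcal I).
\]
Then $U=\Gamma\cap\Pi^n$ is contained in $H^n$. We call $\Gamma$
\emph{degenerate} if the first coordinates of the elements of $U$ have
cyclic image in $J[\ell]$.

\begin{proposition}\label{prop:thin}
Suppose that $\Gamma$ is not degenerate, and let $v$ be a test prime. Let
$\cK_v$ be the set of all $\Gamma$-conjugates of the elements
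$\rho_P(\phi_v)$, $P\in\mathcal P$. Then $\cK_v$ has density at most $1/2$
in every coset of $[\Gamma,\Gamma]$.
\end{proposition}

We cannot assume that $v$ splits in $L_P$, so we work with $n$th powers.
For $y\in E$, let $z(y)\in\Pi$ be the first coordinate of $y^n\in\Pi^n$.
The proof needs three lemmas, in which we keep the hypotheses of the
proposition.

\begin{lemma}\label{lem:reduction}
The elements $z(y)$ with $y\in\cK_v$ lie in $O(\cL^{6n})$ classes under
conjugation by $H$. They all have the same image in $\Phi$ as $\phi_v^n$.
\end{lemma}

\begin{proof}
Write $y=\rho_P(\sigma\phi_v\sigma^{-1})$ with $\sigma\in\mathcal I$. As
$\sigma$ acts trivially on $H$,
\[
 z(y)=\kappa_{\widetilde P}(\sigma\phi_v^n\sigma^{-1})
 =\kappa_{\sigma^{-1}\widetilde P}(\phi_v^n).
\]
The torsor is \'etale at the place defining $\phi_v$. So the $H$-conjugacy
class of this element depends only on the reduction of $\sigma^{-1}P$ at
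that place. This reduction is a point of a curve of genus $g$ over a field
with $(\Nm v)^n$ elements.
\end{proof}

\begin{lemma}\label{lem:conjugacy}
Let $z\in\Pi$ have the same image in $\Phi$ as $\phi_v^n$, and let
$a\in H\cap(1+\fI^j)$. If $az$ is $H$-conjugate to $z$, then
$a-1\in\ell^m\Lambda$.
\end{lemma}

\begin{proof}
Conjugation by $z$ induces a ring automorphism $\alpha$ of $\Lambda$, which
acts on the graded pieces as $\phi_v^n$. For $1\leq i\leq j$, the operator
$\phi_v^n$ on $\gr_i$ is congruent to $u^{ni}$ modulo $\ell^{e+1}$. So
$\phi_v^n-1$ is $\ell^{e_i}$ times an automorphism of $\gr_i$, where
$m\leq e_i\leq e$.

Suppose that $hzh^{-1}=az$. Then $h=a\,\alpha(h)$, and so
$h-\alpha(h)=a-1\in\fI^j$. We claim that
\[
 h-1\in\fI^i+\ell^{s-(i-1)e}\Lambda\qquad(1\leq i\leq j).
\]
This is clear for $i=1$. Suppose that it holds for some $i<j$. As the
graded pieces are free, $h-1$ defines an element of
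$\gr_i/\ell^{s-(i-1)e}$. This element is killed by $\alpha-1$, so it is
divisible by $\ell^{s-ie}$. This proves the claim for $i+1$. Taking $i=j$
gives $h-1\in\fI^j+\ell^m\Lambda$. Since $\alpha$ is trivial on
$\gr_j/\ell^m$, we conclude that $a-1=h-\alpha(h)\in\ell^m\Lambda$.
\end{proof}

Let $U_i$ be the lower central series of $U$. For $i\leq j$, the map
$a\mapsto a-1$ is a homomorphism $U_i\to(\gr_i/\ell^m)^n$; call its image
$\fu_i$. These maps take commutators to Lie brackets, and $\fu_i$ is
spanned by brackets of $i$ elements of $\fu_1$. The group $E$ acts on the
$\fu_i$, compatibly with brackets. If $y\in\cK_v$ then $y^n$ acts
trivially, because all conjugates of $\phi_v$ lie in $G_{K_1}$.

As $\Gamma$ is not degenerate, the first projection of $\fu_1$ modulo
$\ell$ contains a plane. Since $g\geq2$, Witt's theorem lets us choose the
basis in \eqref{eq:labute} so that this plane is $\langle a_1,a_2\rangle$
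or $\langle a_1,b_1+a_2\rangle$. Let $\fh=\bigoplus\fh_i$ be the free Lie
algebra over $\Z_\ell$ on $a_1,a_2$, a direct summand of the free
associative algebra. Take the first projection, and then set all generators
other than $a_1,a_2$ equal to zero. This gives surjections
\[
 \varpi:\fu_i\longrightarrow\fh_i/\ell^m\qquad(1\leq i\leq j),
\]
compatible with brackets. Let $r$ be the rank of $\fh_{i_0}$. Witt's
formula gives $r\geq2^{i_0}/(2i_0)$, so $r/\log\cL\to\infty$.

\begin{lemma}\label{lem:norm}
For $y\in\cK_v$, let $N_y=1+y+\dots+y^{n-1}$ act on $\fu_j$. Then
$|\varpi(N_y\fu_j)|\geq\ell^{\,r/n-1}$.
\end{lemma}

\begin{proof}
Extend scalars to the discrete valuation ring $\OO=\Z_\ell[\mu_n]$, with
uniformiser $\pi$. For $\zeta\in\mu_n$, let $\fu^\zeta$ be the
$\zeta$-eigenspace of $y$ on $\fu_{i_0}\otimes\OO$, and let
$V_\zeta\subseteq\fh_{i_0}\otimes\OO$ be the preimage of
$\varpi(\fu^\zeta)$. The operator $\sum_{t=0}^{n-1}\zeta^{-t}y^t$ maps into
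$\fu^\zeta$, and these operators sum to $n$. Hence
$\sum_\zeta V_\zeta\supseteq n\fh_{i_0}\otimes\OO$.

Some $V_\zeta$ has at least $r/n$ elementary divisors dividing $n$.
Otherwise the basis vectors belonging to such divisors, for all $\zeta$
together, would number fewer than $r$. A surjective linear form vanishing
on them would then map $\sum V_\zeta$ into $n\pi\OO$, which is impossible.
So for some $\zeta$ there are $x_0,\dots,x_k\in\fh_{i_0}\otimes\OO$,
independent modulo $\pi$, with $k\geq r/n-1$ and $nx_t\in V_\zeta$ for all
$t$.

A bracket of $n$ elements of $\fu^\zeta$ has degree $ni_0=j$ and is fixed
by $y$, so $N_y$ multiplies it by $n$. Hence $\varpi(N_y\fu_j)\otimes\OO$
contains the classes of
\[
 n^{n+1}\ad(x_0)^{n-1}x_t\qquad(1\leq t\leq k).
\]
In a free Lie algebra over a field, the centraliser of a nonzero element is
the line it spans. So the elements $\ad(x_0)^{n-1}x_t$ are independent
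modulo $\pi$. As $\ell^m\nmid n^{n+1}$, the group $\varpi(N_y\fu_j)$ needs
at least $k$ generators.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:thin}]
The group $U_j$ is abelian, normal in $E$, and contained in
$[\Gamma,\Gamma]$. It suffices to bound the density of $\cK_v$ in a coset
$U_jy$ with $y\in\cK_v$. For $a\in U_j$ we have $(ay)^n=N_y(a)y^n$, where
$N_y(a)=\prod_{t=0}^{n-1}y^tay^{-t}$. By Lemma~\ref{lem:conjugacy}, the
$H$-conjugacy class of $z(ay)$ determines the image of $N_y(a)$ in
$\fh_j/\ell^m$. This image is a homomorphic function of $a\in U_j$. By
Lemma~\ref{lem:reduction} it takes $O(\cL^{6n})$ values on the $a$ with
$ay\in\cK_v$. By Lemma~\ref{lem:norm} it takes at least $\ell^{r/n-1}$
values in all. The density is therefore $O(\cL^{6n}\ell^{-r/n})=o(1)$.
\end{proof}

\section{Points over \texorpdfstring{$\ell$}{l}-extensions}\label{sec:points}

We keep the notation of Lemma~\ref{lem:cover}. Let $M/K$ be a Galois
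extension of bounded degree containing $K_0$, with
$\log|\disc M|\leq\cL^2$. In this section we consider points
$P\in C(\Kbar)$ with
\begin{equation}\label{eq:points}
 L_P\subseteq M(\ell),\qquad[L_P:K_0]\leq d.
\end{equation}
For such points $\rho_P$ factors through $\cG=\Gal(M(\ell)/K)$. Let $\fr_P$
be the product of the primes of $K$ outside $S$ which ramify in $L_P$.

\begin{theorem}\label{thm:points}
Let $\mathcal R$ be the set of ideals $\fr_P$, for points satisfying
\eqref{eq:points} and the following conditions.
\begin{enumerate}
\item The ideal $\fr_P$ has norm at most $X$ and has at most $\cL^2$ prime
factors.
\item At least $\cL^{1/2}$ of these are large, have norm $1$ modulo $\ell$,
and have ramification index exactly $\ell$ in $L_P$.
\end{enumerate}
Then $\sum_{\fr\in\mathcal R}1/\Nm\fr\leq\exp(-\cL^3)$, uniformly in $M$.
\end{theorem}

We first deal with the case not covered by Proposition~\ref{prop:thin}.

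\begin{lemma}\label{lem:degenerate}
Let $(\rho_x)_{x\in A}$ be a uniform family with $I\neq\varnothing$ and all
$\gamma_i\neq1$. Suppose that $\rho_x=\rho_{P_x}$ for points $P_x$
satisfying \eqref{eq:points}, with $[L_{P_x}:K]=n$. If $\Gamma$ is
degenerate, then $\nu(A)\leq X_0^{-1/2}$.
\end{lemma}

\begin{proof}
Modulo $\Gamma$ the maps $\rho_x$ agree on generators, so they cut out one
field. Let $F$ be its compositum with $K_0$. Then $[F:K]\ll2^\lambda$ and
$F/K$ is unramified outside $\Sigma$. For $P=P_x$ we have
$\rho_P(G_{FL_P})=U$. The quotient of $C_H$ by the kernel of
$H\to J[\ell]$ is $C'$. Since $\Gamma$ is degenerate, the image of
$\widetilde P$ in $C'$ has degree at most $\ell$ over $FL_P$. It therefore
has degree at most $\ell d$ over $F$.

The quotient of $\cG$ by the inertia groups outside $\Sigma$ is generated
by $\Theta$. By Schreier's bound, the image of $G_F$ in this quotient has
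$O(2^\lambda\cL^2)$ generators. Kummer theory embeds $J'(F)/\ell J'(F)$ in
the homomorphisms from this image to $J'[\ell]$. So $J'(F)$ has rank
$O(2^\lambda\cL^2)$, which is at most $D$.

As $C'$ has gonality greater than $2\ell d$, its $\ell d$th symmetric power
maps injectively to $J'$. The image $V$ contains no translate of a nonzero
abelian subvariety \cite{AH,Frey}. By R\'emond's theorem
\cite[Th\'eor\`eme~1.2]{Rem}, there is a constant $c_0$, depending only on
$V$ and $J'$, such that $V$ meets every subgroup of $J'(\Kbar)$ of rank $r$
in at most $c_0^{r+1}$ points. Adding multiples of a rational point above
$o$ to divisors of smaller degree, we see that $C'$ has at most
$\exp(O(D))$ points of degree at most $\ell d$ over $F$.

So there are at most $\exp(O(D))$ possibilities for $P_x$. The entries of
$x$ are the primes outside $\Sigma$ which ramify in $L_{P_x}$. Hence
$|A|\leq|I|!\exp(O(D))\leq X_0^{1/2}$. Each tuple has measure at most
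$X_0^{-1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:points}]
By Lemma~\ref{lem:exceptional}, the ideals with a prime factor which is not
admissible contribute $O(X_0^{-1/2}\log X)$. We discard them. For each
remaining $\fr$ choose a point $P$, and write $\fr=\fp_1\cdots\fp_r$, where
the first $\lceil\cL^{1/2}\rceil$ primes are as in (2). Let $\Theta_0$ be
the set of further generators given by Lemma~\ref{lem:generators}. The
\emph{type} of $\fr$ consists of the integers $r$ and $n=[L_P:K]$, the
restriction of $\rho_P$ to $\Theta_0$, and the elements
$\gamma_i=\rho_P(t_{\fp_i})$ of $\Pi\wr S_n$. By Lemma~\ref{lem:sizes}
there are at most $\exp(\cL^3)$ types. Moreover,
$1/\Nm\fr\leq\exp(\cL^3)\,\nu(\fp_1,\dots,\fp_r)$. So it suffices to show
that the tuples of each type have measure at most $\exp(-\cL^4)$.

Fix a type. It determines the image $E$ of $\rho_P$. For
$i\leq\lceil\cL^{1/2}\rceil$, the element $\gamma_i$ has order $\ell$. From
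these indices remove successively $c\lambda$ subsets, each of size at most
$\lambda$. Choose each subset so that its $\gamma_i$ have the same normal
closure in $E$ as all the $\gamma_i$ with $i\leq\lceil\cL^{1/2}\rceil$ not
previously removed. This is possible because $|E|\leq2^\lambda$ and
$c\lambda^2<\cL^{1/2}$. The normal closures are nontrivial and form a
decreasing chain, so they take at most $\lambda$ values. Hence $c$ of the
subsets, say $I_1,\dots,I_c$, have the same normal closure $\Gamma$. Let
$I$ be their union.

Now fix the primes $\fp_i$ with $i\notin I$. Let $\Sigma$ consist of these
primes, the primes in $S$, and those ramified in $M$. Let $\Theta$ consist
of $\Theta_0$ and the $t_\fp$ with $\fp\in\Sigma\setminus S$. The remaining
tuples $x=(\fp_i)_{i\in I}$ form a set $A$, on which the $\rho_P$ are a
uniform family. Also $\Gamma\subseteq\rho_P(\mathcal I)$ for each $P$. If
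$\Gamma$ is degenerate, we apply Lemma~\ref{lem:degenerate}. Otherwise we
choose $\lceil\cL^5\rceil$ test primes outside $\Sigma$. Lemma~\ref{lem:sizes}
and Proposition~\ref{prop:thin} then supply the hypotheses of
Theorem~\ref{thm:sieve}. In both cases $\nu(A)\leq\exp(-\cL^4)$. Averaging
over the fixed primes completes the proof.
\end{proof}

\section{Counting fields}\label{sec:fields}

\subsection{Proof of Theorem~\ref{thm:count}}
Write $\omega(\ff)$ for the number of prime factors of an ideal $\ff$. Call
a squarefree ideal \emph{typical} if it has at most $\cL^{3/2}$ prime
factors, of which at least $\cL^{1/2}$ are large.

\begin{lemma}\label{lem:typical}
Fix $b\geq1$ and $\eta>0$. Uniformly for $X^\eta\leq T\leq X$, the sum of
$b^{\omega(\ff)}$ over the squarefree ideals of norm at most $T$ which are
not typical is at most $T(\log X)^{-1+o(1)}$.
\end{lemma}

\begin{proof}
Let $w\geq0$ be multiplicative, supported on squarefree ideals and bounded
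on primes. The standard mean value bound \cite[Theorem~III.3.5]{Ten} gives
\[
 \sum_{\Nm\ff\leq T}w(\ff)\ll\frac T{\log T}
 \exp\Bigl(\sum_{\Nm\fp\leq T}\frac{w(\fp)}{\Nm\fp}\Bigr).
\]
Taking $w(\fp)=2b$ shows that the ideals with too many prime factors
contribute $O(2^{-\cL^{3/2}}T(\log X)^{2b})$. Next take $w(\fp)=1/\cL$ for
large $\fp$ and $w(\fp)=b$ otherwise. This shows that the ideals with too
few large prime factors contribute
\[
 \ll(b\cL)^{\cL^{1/2}}(\log X_0)^b\frac T{\log T}=T(\log X)^{-1+o(1)}.
 \qedhere
\]
\end{proof}

Let $G\leq S_n$ be transitive and nilpotent, and put $a=a(G)$ and $b=|G|$.
An element of index $a$ has prime order, since otherwise a nontrivial power
would have smaller index. The group $G$ is the product of its Sylow
subgroups $G_p$, and $\{1,\dots,n\}$ is a product of transitive $G_p$-sets.
So $\ind(\gamma)/n\in\Z[1/p]\cap(0,1)$ for $1\neq\gamma\in G_p$. It follows
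that all elements of index $a$ have the same prime order $\ell$. Apply
Lemma~\ref{lem:cover} with this $\ell$ and $n_0=|G|$, and enlarge $S$ to
contain the divisors of $|G|$.

Let $L$ be a $G$-extension with $\Nm\dd_L\leq X$. At $\fp\notin S$, the
exponent of $\dd_L$ is the index of a generator of inertia. Write
$\dd_L=\ff^a\fg$, where $\ff$ is the product of the primes outside $S$ with
exponent exactly $a$. Each prime factor of $\ff$ has inertia group of order
$\ell$. It has norm $1$ modulo $\ell$, since it is tamely ramified in an
$\ell$-extension of $K$. Each prime factor of $\fg$ outside $S$ has
exponent at least $a+1$. Summing over all such ideals, we have
\begin{equation}\label{eq:gsum}
 \sum_\fg b^{\omega(\fg)}(\Nm\fg)^{-\sigma}<\infty
 \qquad\text{for }\sigma>1/(a+1).
\end{equation}
Apply Lemma~\ref{lem:generators}, with $M=K$, to each prime dividing $|G|$.
It shows that there are $O(b^k)$ $G$-extensions unramified outside $S$ and
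$k$ given primes.

By \eqref{eq:gsum}, the number of fields with $\Nm\fg>\exp(\cL^{3/2})$ is
\[
 \ll X^{1/a}(\log X)^b\sum_{\Nm\fg>\exp(\cL^{3/2})}
 \frac{b^{\omega(\fg)}}{(\Nm\fg)^{1/a}}\ll\frac{X^{1/a}}{\log X}.
\]
So assume that $\Nm\fg\leq\exp(\cL^{3/2})$. Lemma~\ref{lem:typical} with
$T=(X/\Nm\fg)^{1/a}$, together with \eqref{eq:gsum}, shows that $\ff$ is
typical for all but $X^{1/a}(\log X)^{-1+o(1)}$ of these fields.

Finally, suppose that $\ff$ is typical and that
$\cY(L)_{\news}\neq\varnothing$. Let $P$ be the point given by
Lemma~\ref{lem:cover}(2). Put $M=K_0\widetilde L^{G_\ell}$. Then $L_P/M$ is
an $\ell$-extension, and $M/K$ is unramified outside $S$ and $\fg$. So
$\log|\disc M|\ll\cL^{3/2}$, and there are at most $\exp(O(\cL^{3/2}))$
possibilities for $M$. The ideal $\fr_P$ is the product of the primes
outside $S$ which ramify in $L$. It has norm at most $X^{1/a}$ and
$O(\cL^{3/2})$ prime factors, and the large prime factors of $\ff$ satisfy
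condition (2) of Theorem~\ref{thm:points}. By that theorem, for each $M$
there are at most $X^{1/a}\exp(-\cL^3)$ possibilities for $\fr_P$. Each of
them accounts for at most $\exp(O(\cL^{3/2}))$ fields. The total is
$O(X^{1/a}/\log X)$, and this proves Theorem~\ref{thm:count}. \qed

\subsection{A lower bound for families}
We twist a given extension by cocycles, as in \cite{KM,Alb}.

\begin{lemma}\label{lem:twists}
Let $\mathcal F$ be a family of $G$-extensions, and let $L_0\in\mathcal F$.
Let $\gamma\in G$ have prime order $\ell$ and lie in an abelian normal
subgroup. There are $\delta>0$ and a set $\mathcal B$ of squarefree ideals,
with $\gg X(\log X)^{-1+\delta}$ elements of norm at most $X$, having the
following property. For each $\ff\in\mathcal B$ there is
$L_\ff\in\mathcal F$, of discriminant $\dd_{L_0}\ff^{\ind(\gamma)}$, such
that $\widetilde L_\ff\widetilde L_0/\widetilde L_0$ is an
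$\ell$-extension. Each prime factor of $\ff$ has norm $1$ modulo $\ell$ and
ramification index $\ell$ in $\widetilde L_\ff$.
\end{lemma}

\begin{proof}
Let $\rho_0:G_K\to G$ define $L_0$. The normal closure $T$ of $\gamma$ is
an $\FF_\ell[G_K]$-module through $\rho_0$. Let $\Sigma$ be a finite set of
places containing those where $\mathcal F$ is prescribed, the archimedean
places, and the divisors of $|G|\dd_{L_0}$. Include also unramified primes
whose Frobenius classes exhaust $G$. Choose a finite Galois extension $F/K$
containing $\widetilde L_0(\mu_\ell)$ over which the finitely many classes
in $H^1(K,T^*)$ unramified outside $\Sigma$ vanish.

Let $\fp\notin\Sigma$ split completely in $F$. Apply Lemma~\ref{lem:PT}
with $W=T^*$ and $\cV=\{\fp\}$. The first image is zero. So there is a
cocycle $f_\fp:G_K\to T$, locally trivial at $\Sigma$ and unramified
outside $\fp$, which sends a generator of tame inertia at $\fp$ to
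$\gamma$. Let $\mathcal B$ be the set of squarefree products of such
primes. By Delange's Tauberian theorem \cite[\S II.7]{Ten}, it has the
stated size, with $\delta=1/[F:K]$.

For $\ff\in\mathcal B$, the map $(\prod_{\fp\mid\ff}f_\fp)\rho_0$ is a
homomorphism $G_K\to G$. It agrees with $\rho_0$ modulo $T$, and it is
locally conjugate to $\rho_0$ at each place of $\Sigma$. Its image meets
every conjugacy class, so it is surjective. Outside $\Sigma$ it is ramified
exactly at $\ff$, with inertia generated by $\gamma$. It defines the
required field $L_\ff$.
\end{proof}

\subsection{Proofs of the remaining statements}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that an element of index $a=a(G)$ lies in an abelian normal
subgroup. It has prime order, so Lemma~\ref{lem:twists} gives
$\gg X^{1/a}(\log X)^{-1+\delta}$ fields in the family with
$\Nm\dd_L\leq X$. Now apply Theorem~\ref{thm:count} with
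$\varepsilon=\delta/2$.

If $G$ is regular, the elements of least index are those whose order is the
least prime dividing $|G|$. A nilpotent group has a central element of this
order. So the hypothesis holds for all families of nilpotent Galois
extensions.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cyclic}]
An extension of prime degree has no proper intermediate field, so every
point of $C(L)\setminus C(K)$ is new. Apply Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:solvable}]
Take $\gamma$ of prime order $\ell$ in an abelian normal subgroup, and
consider the fields $L_\ff$ of Lemma~\ref{lem:twists} with $\Nm\ff\leq X$.
Apply Lemma~\ref{lem:cover} with $n_0=|G|$, and enlarge $S$ to contain the
divisors of $\dd_{L_0}$. Suppose that $\ff$ is typical and that $L_\ff$
supports a new point. Then the part of $\ff$ prime to $S$ lies in the set
$\mathcal R$ of Theorem~\ref{thm:points}, for $M=K_0\widetilde L_0$. By
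that theorem and Lemma~\ref{lem:typical}, at most $X(\log X)^{-1+o(1)}$ of
the fields $L_\ff$ support a new point. There are
$\gg X(\log X)^{-1+\delta}$ of them in all.
\end{proof}

\begin{remark}\label{rem:closure}
The proof of Theorem~\ref{thm:count} uses only that $K(y)$ and $L$ have the
same Galois closure. We may therefore apply it, and
Lemma~\ref{lem:twists}, to the fields $\widetilde L$. Each of these has a
bounded number of subfields. It follows that Conjecture~\ref{conj} holds
for every transitive nilpotent group, with no further hypothesis, if the
fields are ordered by the discriminants of their Galois closures.
\end{remark}

\end{document}
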